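\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setenumerate{label=(\arabic*)}

\usepackage{thmtools}
\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Definition,sibling=theorem]{bigdefinition}
\declaretheorem[name=Lemma,numberwithin=section]{lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator*{\colim}{colim}


\begin{document}
\title{Reeb chords, connected sums, and Tate residues}
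\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove the Arnol'd chord conjecture in $ST^{*}M$, for all closed Legendrians and all contact forms, when $M$ is any closed simply connected four-manifold. We also prove it when $M$ is a connected sum of dimension at least three whose summands are not covered by mod $2$ homology spheres; one extra hypothesis is needed if $M$ is simply connected and has only two summands. A Legendrian without chords gives rise to a local system of Tate vector spaces on $M$. A residue computation shows that the Poincar\'e dual of every sphere in $M$ vanishes on the Legendrian. A twisting argument shows that only a few of the classes detected by spheres can do so.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

\subsection{The chord property}
\label{sec:chord-property}

Let $M$ be a closed connected manifold of dimension $n$, and give $ST^{*}M$ its standard contact structure. This paper is about the following case of Arnol'd's chord conjecture \cite{arnold}.

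\begin{bigdefinition}
  The manifold $M$ has the \emph{chord property} if every closed Legendrian in $ST^{*}M$ has a non-constant Reeb chord, for every contact form.
\end{bigdefinition}

Bro\'ci\'c and Cant \cite{BC} proved that $M$ has the chord property if it is the target of a submersion from a product of spheres. Such a manifold has virtually abelian fundamental group and rationally elliptic universal cover. Their proof uses relations in the BV algebra of the free loop space, and it is not clear where to find such relations once the loop space grows exponentially. We give a different mechanism, which is at its best in the presence of exponential growth.

Homology is taken with coefficients in $k=\mathbb{F}_{2}$. We call a closed manifold \emph{spherelike} if its universal cover is closed and has the mod $2$ homology of a sphere. We write $N^{\circ}$ for the complement of an open ball in $N$.

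\begin{theorem}\label{theorem:sums}
  Let $M=M_{1}\#\cdots\#M_{j}$, where $j\ge 2$, $n\ge 3$, and no summand is spherelike. Then $M$ has the chord property in each of the following cases:
  \begin{enumerate}
  \item\label{case:nsc} $M$ is not simply connected;
  \item\label{case:three} $j\ge 3$;
  \item\label{case:rich} $M$ is simply connected and the map $H_{*}(\Omega M_{1}^{\circ})\to H_{*}(\Omega M_{1})$ has infinite dimensional image.
  \end{enumerate}
\end{theorem}

Our second result applies to manifolds which need not split smoothly. We denote the universal cover by $\tilde{M}$, and normalize the Lusternik--Schnirelmann category so that $\cat(\mathit{pt})=0$.

\begin{theorem}\label{theorem:dual}
  Suppose $\sigma_{1},\dots,\sigma_{r}$ and $\sigma_{1}',\dots,\sigma_{r}'$ are maps from spheres of dimension at least two into $\tilde{M}$, such that $\dim\sigma_{i}+\dim\sigma_{i}'=n$, and such that $\sigma_{i}\cdot\sigma_{j}'=\delta_{ij}$ mod $2$ whenever the dimensions are complementary. Then $M$ has the chord property in each of the following cases:
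  \begin{enumerate}
  \item $\pi_{1}(M)$ is infinite and $r\ge 1$;
  \item $\pi_{1}(M)$ is finite and $r>\cat(\tilde{M})$.
  \end{enumerate}
\end{theorem}

\subsection{Examples of manifolds with the chord property}
\label{sec:examples}

\subsubsection{Four-manifolds}

\begin{corollary}\label{corollary:four}
  Every closed four-manifold with finite fundamental group has the chord property. So does every closed four-manifold whose universal cover has a non-zero mod $2$ intersection form.
\end{corollary}

This includes the K3 surface, all other simply connected complex surfaces, and the blow-up of any closed four-manifold.

\subsubsection{Highly connected manifolds}

An $(m-1)$-connected $2m$-manifold, $m\ge 2$, has category at most $2$, and its middle homology is spherical. By Theorem \ref{theorem:dual} it has the chord property if its middle Betti number is at least $3$.

\subsubsection{Stabilizations}

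The hypothesis in Theorem \ref{theorem:sums}\ref{case:rich} holds if the top cell of $M_{1}$ is inert (see \cite{HL,theriault}), since $H_{*}(\Omega M_{1})$ is always infinite dimensional. For instance it holds if $M_{1}$ is a product of two manifolds of positive dimension. Thus, if $N$ is \emph{any} closed manifold of dimension $a+b\ge 3$ which is not spherelike, and $a,b\ge 1$, then $N\#(S^{a}\times S^{b})$ has the chord property.

\subsection{Methods of proof}
\label{sec:methods}

We first fix some conventions.
\begin{itemize}
\item Functors are derived and categories are stable $\infty$-categories. A \emph{local system} $L$ is a locally constant sheaf of complexes, i.e., a module over the chains on the based loop space. We write $H_{*}(L)$ for the homology of a stalk, and call $L$ \emph{finite} if $H_{*}(L)$ is finite dimensional. The shift $[1]$ raises homological degree.
\item $K=k[T^{\pm 1}]$ with $|T|=1$. A $K$-module is the same as an ungraded vector space with a differential. These coefficients allow us to treat all Legendrians, whatever their Maslov and Stiefel--Whitney classes.
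\item A \emph{chordless Legendrian} is a closed connected Legendrian $\Lambda\subset ST^{*}M$ which has no non-constant Reeb chord for some contact form. We denote the projection by $p:\Lambda\to M$.
\end{itemize}

The first step converts a chordless Legendrian into a sequence of sheaves $G=(\cdots\to G_{t}\to G_{t+1}\to\cdots)$, indexed by the Reeb time $t\in\Z$. Write $G(c)_{t}=G_{t+c}$. Two sequences are \emph{interleaved} if there are maps $G\to G'(c)$ and $G'\to G(c)$ whose two composites are the structure maps.

\begin{theorem}\label{theorem:quantization}
  Let $\Lambda$ be a chordless Legendrian and let $\cA$ be a local system of associative algebras on $M$. There is a functor $E\mapsto G(E)$, from local systems of $p^{*}\cA\otimes K$-modules on $\Lambda$ to sequences of sheaves of $\cA\otimes K$-modules on $M$, which commutes with colimits and with tensoring by local systems from $M$, such that:
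  \begin{enumerate}[label=(G\arabic*)]
  \item\label{G1} $\Hom(G_{s}(E),G_{t}(E'))$ vanishes for $s>t$, and is identified with $\Hom(E,E')$ for $s\le t$ by the functor and the structure maps;
  \item\label{G2} over a geodesically convex open set containing $x$, the sequence $G(E)$ is interleaved with the sequence of constant sheaves with stalk $G(E)_{x}$;
  \item\label{G3} if $\cA=k$ and $E=K$, then the cones of $G_{t,x}\to G_{t+1,x}$ are finite dimensional over $K$, for generic $x$.
  \end{enumerate}
\end{theorem}

This is a consequence of standard microlocal sheaf theory, and is proved in Appendix \ref{sec:appendix}. Up to bounded shifts of time, $G$ is a local system on $M$. When $E=K$, its stalk is a Tate vector space and its endomorphism ring is $H^{*}(\Lambda)$.

The second step is the main new ingredient. Given a map $\sigma:S^{b}\to M$, a local system $L$, and a section $\ell\in H^{0}(S^{b};\sigma^{*}L)$, denote by $\sigma_{!}\ell\in H^{n-b}(M;L)$ the Poincar\'e dual class.

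\begin{theorem}\label{theorem:residue}
  Let $\Lambda$ be a chordless Legendrian and let $b\ge 2$. Suppose that $M$ is simply connected or that $H_{b-1}(L)=0$. Then $p^{*}\sigma_{!}\ell=0$.
\end{theorem}

The integral over $\Lambda$ is a Tate residue. For classes supported on a sphere it takes the form $\mathrm{res}(y\,du)$, where $u$ is the monodromy around the sphere and $y$ is a class coming from $\Lambda$. The absence of chords makes $y$ nilpotent, and then the residue vanishes.

The third step pushes in the opposite direction. A subset of a group is \emph{syndetic} if finitely many of its right translates cover the group.

\begin{theorem}\label{theorem:twisting}
  Let $\Lambda$ be a chordless Legendrian.
  \begin{enumerate}
  \item\label{twist:finite} Suppose $M$ is simply connected. Let $L$ and $L'$ be finite local systems, on $M$ and $\Lambda$ respectively, with homology in degrees $\ge 2$. Let $\gamma\in H^{0}(M;L)$, and let $f:p^{*}L\to L'$ satisfy $f(p^{*}\gamma)=0$. Let $V\subset H_{*}(L)$ be the $H_{*}(\Omega M)$-submodule generated by the values $\gamma(\sigma)\in H_{m}(L)$ on those spheres $\sigma:S^{m}\to M$, $m\ge 2$, along which $L$ is constant. Then:
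    \begin{equation*}
      \dim f(V)\le \cat(M).
    \end{equation*}
  \item\label{twist:infinite} Suppose $\pi=\pi_{1}(M)$ is infinite. Let $\sigma:S^{m}\to\tilde{M}$, $m\ge 2$, and let $\tilde{\Lambda}$ be a component of the preimage of $\Lambda$ in $ST^{*}\tilde{M}$. There is no syndetic set $S\subset\pi$ such that the classes $g\sigma$, $g\in S$, are linearly independent in $H_{m}(\tilde{M})/p_{*}H_{m}(\tilde{\Lambda})$.
  \end{enumerate}
\end{theorem}

To see the conflict, let $M$ be a K3 surface. Every class in $H^{2}(M)$ is dual to a sphere, so Theorem \ref{theorem:residue} says that all $22$ dimensions of $H^{2}(M)$ vanish on $\Lambda$. Theorem \ref{theorem:twisting} allows at most two. For connected sums we apply Theorem \ref{theorem:residue} to the separating sphere, with non-trivial coefficients.

\subsection{Survey of related results}
\label{sec:survey}

\subsubsection{Known cases}

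The chord conjecture holds in contact three-manifolds \cite{HT}, on boundaries of subcritical domains \cite{mohnke}, and more generally on boundaries of Liouville domains with vanishing symplectic cohomology \cite{zhou}. Shelukhin \cite{shelukhin} recently proved it for a class which includes prequantizations of symplectically aspherical manifolds. In an arbitrary cosphere bundle it holds for conormals \cite{BCS}.

The works closest to ours are \cite{BC}, discussed above, and that of Guo and Zhou \cite{GZ}, who treat $T^{3}$, $S^{1}\times S^{2}$ and $S^{3}$. They also treat \emph{contact} connected sums of these cosphere bundles, which are different from the cosphere bundles of connected sums considered here. We use \cite{BC} only for the four-manifolds with $b_{2}\le 2$ in Corollary \ref{corollary:four}.

\subsubsection{Sheaves}

The construction behind Theorem \ref{theorem:quantization} is Guillermou's \cite{guillermou}, in the form developed by Nadler--Shende \cite{NS} and Kuo--Li \cite{KL}. Hu, Shende and Wang \cite{HSW} approach the chord conjecture through the fully faithful functor produced by a chordless Legendrian. They show that the general algebraic statement which would exclude such functors is false. Our argument uses in addition the tensor product with local systems on $M$, and the nilpotence of cohomology classes.

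\subsubsection{Residues}

The trace formalism in \S\ref{sec:residues} is due to Tate \cite{tate}. Our local system is a sheaf-theoretic relative of the Rabinowitz Fukaya category \cite{GGV}. Tate vector spaces were brought into Rabinowitz Floer theory by Cieliebak and Oancea \cite{CO}, and its Calabi--Yau pairing is described by a residue in the work of Gao \cite{gao}. The proof of Lemma \ref{lemma:nilpotent} is a version with homotopies of the classical identity $\mathrm{res}(y\,du)^{2}=\mathrm{res}(y^{2}u\,du)$ in characteristic two.

\subsubsection{Twisted coefficients}

The idea of twisting by a class detected on a sphere comes from Ritter \cite{ritter} and Albers--Frauenfelder--Oancea \cite{AFO}; its use for chords is discussed in \cite{BC}. In those works the twisted theory vanishes. A mod $2$ class only provides a nilpotent twist, so we use several twists at once and compare their number with $\cat(M)$.

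\subsubsection{What remains open}

We do not prove the chord property for all closed manifolds. Aspherical manifolds contain no essential spheres, and our method says nothing about them. Theorem \ref{theorem:sums} also omits some simply connected sums with two summands, such as $\mathbb{C}P^{3}\#\mathbb{C}P^{3}$. Finally, we use the Reeb flow for all time, so unlike \cite{BC} we obtain no bound on the length of the chord.

\section{Proofs}
\label{sec:proofs}

This section is organized as follows:
\begin{itemize}
\item \S\ref{sec:local-system} turns the sheaves of Theorem \ref{theorem:quantization} into local systems;
\item \S\ref{sec:residues} proves Theorem \ref{theorem:residue};
\item \S\ref{sec:twisting} proves Theorem \ref{theorem:twisting};
\item \S\ref{sec:dual-spheres} proves Theorem \ref{theorem:dual} and Corollary \ref{corollary:four};
\item \S\ref{sec:connected-sums} proves Theorem \ref{theorem:sums}.
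\end{itemize}
Throughout, $\Lambda$ is a chordless Legendrian. It lifts to any finite cover of $M$, so the chord property descends from finite covers. Since we work over $k$, Poincar\'e duality holds with coefficients in any local system and involves no twist.

We will use the following standard fact several times.

\begin{lemma}\label{lemma:ghost}
  Let $N$ be a closed connected manifold, and let $J\to X$ be a map of local systems on $N$ which vanishes on the homology of a stalk. Then $J^{\otimes r}\to X^{\otimes r}$ is null for $r>\cat(N)$.
\end{lemma}
\begin{proof}
  Over a field, a map of complexes which is zero on homology is null. So the map is null over each open set which is contractible in $N$, and $r$ such sets cover $N$. Now take the product of the relative classes.
\end{proof}

\subsection{From sequences of sheaves to local systems}
\label{sec:local-system}

Fix $\cA$, $E$ and $G=G(E)$ as in Theorem \ref{theorem:quantization}. For an open set $U\subset M$, let $\cQ(U)$ be the category of sequences of sheaves of $\cA\otimes K$-modules on $U$, with the maps $F\to F(1)$ inverted:
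\begin{equation*}
  \Hom_{\cQ(U)}(F,F')=\colim_{c\to\infty}\Hom(F,F'(c)).
\end{equation*}
Define $\cQ_{x}$ in the same way using $\cA_{x}\otimes K$-modules. These form a local system of categories on $M$.

Filtered colimits commute with finite limits, so the morphism complexes of $\cQ$ satisfy descent for finite covers. If $U$ is convex and $x\in U$, the constant sheaf functor $\cQ_{x}\to\cQ(U)$ is fully faithful, and its essential image contains $G|_{U}$ by \ref{G2}. Using a finite cover by convex sets, we see that $G$ determines a flat section $R$ of $x\mapsto\cQ_{x}$. Denote by:
\begin{equation*}
  X=\mathcal{E}\mathit{nd}(R)
\end{equation*}
its local system of endomorphism algebras.

\begin{lemma}\label{lemma:global-sections}
  If $J$ is a finite local system on $M$, then:
  \begin{equation*}
    \Hom(J,X)\simeq\Hom(p^{*}J\otimes E,E).
  \end{equation*}
\end{lemma}
\begin{proof}
  Since $J$ is finite, descent identifies the left side with $\Hom_{\cQ(M)}(J\otimes G,G)$. The complex $\Hom(J\otimes G,G(c))$ is the limit of $\Hom(J\otimes G_{s},G_{t+c})$ over the contractible poset of pairs $s\le t$. For $c\ge 0$ this diagram is constant by \ref{G1}, with value $\Hom(p^{*}J\otimes E,E)$.
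\end{proof}

\subsection{Residues}
\label{sec:residues}

In this section $\cA=k$ and $E=K$. We regard $K$-modules as ungraded complexes, so Lemma \ref{lemma:global-sections} identifies $H^{*}(M;X)$ with the total cohomology ring $H^{*}(\Lambda)$.

Let $\cO=p_{*}k$ be the local system of cochain algebras of the homotopy fibres of $p$. The object $E$ is a module over $p^{*}\cO$. Hence $G$ is a module over $\cO$, and there is a map of local systems of algebras:
\begin{equation}\label{eq:O-to-X}
  \cO\to X,
\end{equation}
which induces the above identification on cohomology.

\subsubsection{Tate vector spaces}

Let $G_{s,t}$ be the cone of $G_{s}\to G_{t}$, and fix a base point $x$ as in \ref{G3}. The stalks of these cones at $x$ are modelled by the quotients $W_{\le t}/W_{\le s}$ of:
\begin{equation*}
  W=\prod_{j\le 0}W_{j}\oplus\bigoplus_{j>0}W_{j},
\end{equation*}
where each $W_{j}$ is finite dimensional and the differential $d$ preserves each $W_{\le t}$. Give $W$ the topology in which the $W_{\le t}$ are a basis of neighbourhoods of zero. Let $\cE$ be the algebra of continuous endomorphisms of $W$, with differential $[d,\,\cdot\,]$. It has ideals:
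\begin{itemize}
\item $I_{+}$, the operators with image in some $W_{\le t}$;
\item $I_{-}$, the operators vanishing on some $W_{\le s}$;
\item $I_{0}=I_{+}\cap I_{-}$.
\end{itemize}
Composing with the projection to $W_{\le 0}$ shows that $I_{+}+I_{-}=\cE$, so there is an exact sequence of bimodules:
\begin{equation}\label{eq:tate-sequence}
  0\to I_{0}\to I_{+}\oplus I_{-}\to\cE\to 0.
\end{equation}
For $a\in I_{0}$, let $\tr(a)$ be the trace of $a$ on $W_{\le t}/W_{\le s}$ for $s\ll 0\ll t$. As in \cite{tate}:
\begin{equation}\label{eq:cyclic}
  \tr[a,a']=0\quad\text{if }(a,a')\in I_{0}\times\cE\text{ or }(a,a')\in I_{+}\times I_{-}.
\end{equation}
Since we work over $\mathbb{F}_{2}$, we also have $\tr(a^{2})=\tr(a)^{2}=\tr(a)$.

Let $h$ be the complex of maps from the stalk of $G_{s,t}$ to the stalk of $G_{s',t'}$. With $s,s'\to-\infty$ and $t,t'\to+\infty$, we have:
\begin{equation}\label{eq:four-formulas}
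  \begin{aligned}
    \cE&=\lim_{t}\,\colim_{t'}\,\lim_{s'}\,\colim_{s}\,h,&\qquad
    I_{0}&=\colim_{s,t'}\,\lim_{t,s'}\,h,\\
    I_{+}&=\colim_{t'}\,\lim_{t}\,\lim_{s'}\,\colim_{s}\,h,&
    I_{-}&=\colim_{s}\,\lim_{t}\,\colim_{t'}\,\lim_{s'}\,h.
  \end{aligned}
\end{equation}
These formulas make sense for any two sequences of sheaves on any open set. They are unchanged by shifting either sequence, so they define bifunctors on $\cQ(U)$, and they satisfy descent for finite covers. Evaluating them on $(R,R)$ turns $\cE,I_{\pm},I_{0}$ into local systems on $M$, and gives an algebra map $X\to\cE$. By descent, the cochains of $M$ with coefficients in these local systems are computed by \eqref{eq:four-formulas}, with $h$ replaced by the global complex $\Hom(G_{s,t},G_{s',t'})$.

For $s,s'<0<t,t'$, property \ref{G1} and the triangles defining the two cones give:
\begin{equation}\label{eq:windows}
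  \Hom(G_{s,t},G_{s',t'})\simeq\left\{
    \begin{aligned}
      &C^{*}(\Lambda;K)&&\text{ if }s\le s'\text{ and }t\le t',\\
      &C^{*}(\Lambda;K)[-1]&&\text{ if }s>s'\text{ and }t>t',\\
      &0&&\text{ otherwise,}
    \end{aligned}\right.
\end{equation}
and the transition maps within each case are isomorphisms. The order of the limits in \eqref{eq:four-formulas} puts $\cE$ in the first case, $I_{0}$ in the second, and $I_{\pm}$ in the third. Therefore:
\begin{equation}\label{eq:cohomologies}
  H^{*}(\Lambda)=H^{*}(M;X)\simeq H^{*}(M;\cE)\quad\text{and}\quad H^{*}(M;I_{\pm})=0.
\end{equation}

\subsubsection{The residue of the top class}

Let $B\to M$ be a based map from a connected space. The monodromy of $R$ is an algebra map $C_{*}(\Omega B)\to\cE$, and the homology of $B$ with coefficients in one of the above local systems is the Hochschild homology of $C_{*}(\Omega B)$ with coefficients in the corresponding bimodule. By \eqref{eq:cyclic}, the trace of the length zero component of a Hochschild chain defines a map $\tr:H_{*}(B;I_{0})\to k$. With $\partial$ the connecting map of \eqref{eq:tate-sequence}, set:
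\begin{equation*}
  \Res=\tr\circ\,\partial:H_{*}(B;\cE)\to k.
\end{equation*}
This is natural in $B$.

\begin{lemma}\label{lemma:top}
  The generator $\nu\in H^{n-1}(\Lambda)$ satisfies $\Res(\nu\cap[M])=1$.
\end{lemma}
\begin{proof}
  We first show that the pairing $H^{*}(M;\cE)\times H_{*}(M;I_{0})\to k$, given by cap product followed by $\tr$, is perfect.

  Let $\underline{I}_{0}$ be the formula for $I_{0}$ in \eqref{eq:four-formulas}, regarded as an ind-pro object without evaluating the limit and colimit. This is again a local system. A morphism $\underline{I}_{0}\to K$ is a functional on $I_{0}$ which, for each fixed $(s,t')$, involves only finitely many matrix entries. These are exactly the functionals $a\mapsto\tr(ya)$ with $y\in\cE$. Thus $\cE=\Hom(\underline{I}_{0},K)$ as bimodules, and so:
  \begin{equation*}
    C^{*}(M;\cE)=\Hom(C_{*}(M;\underline{I}_{0}),K).
  \end{equation*}
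  By Poincar\'e duality and \eqref{eq:windows}, the ind-pro object $C_{*}(M;\underline{I}_{0})$ is constant and finite dimensional. Hence the pairing is perfect.

  By \eqref{eq:cohomologies} and Poincar\'e duality, $\partial$ is an isomorphism on $H_{*}(M;\cE)$. So $\partial(\nu\cap[M])$ pairs non-trivially with some $y\in H^{*}(\Lambda)$. Since \eqref{eq:tate-sequence} is a sequence of bimodules, this says that $\Res(y\nu\cap[M])=1$. Finally, $y\nu$ is either $0$ or $\nu$.
\end{proof}

\subsubsection{Residues on a sphere}

\begin{lemma}\label{lemma:nilpotent}
  Let $\sigma:S^{b}\to M$, $b\ge 2$, and let $w\in H^{*}(S^{b};\cE)$. If the restriction of $w$ to a point is nilpotent in the ring $H_{*}(\cE)$, then $\Res(w\cap[S^{b}])=0$.
\end{lemma}
\begin{proof}
  We have $C_{*}(\Omega S^{b})\simeq k[u]$, so the monodromy is an element $u\in\cE$ with $[d,u]=0$. Homology with coefficients in a bimodule is computed by the cone of $[u,\,\cdot\,]$. A cycle with coefficients in $\cE$ is thus a pair $(y,z)$ with:
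  \begin{equation*}
    [d,y]=0\quad\text{and}\quad[d,z]=[u,y],
  \end{equation*}
  and the boundaries are the pairs $([d,g],[u,g]+[d,g'])$. If $(y,z)$ represents $w\cap[S^{b}]$, then $y$ represents the restriction of $w$ to a point.

  Pick $D,U,Y,Z\in I_{+}$ congruent to $d,u,y,z$ modulo $I_{-}$. By the definition of $\partial$, and then by \eqref{eq:cyclic}:
  \begin{equation*}
    \Res(y,z)=\tr([d,Z]+[u,Y])=\tr(a),\quad\text{where }a=[D,Z]+[U,Y].
  \end{equation*}
  The elements $a$, $D^{2}$, $[D,U]$ and $[D,Y]$ lie in $I_{0}$. Write $A=[D,Z]$ and $B=[U,Y]$, and let $\equiv$ denote equality up to traceless elements of $I_{0}$. Using \eqref{eq:cyclic} and characteristic two, we compute:
  \begin{equation*}
    \begin{aligned}
      a^{2}&=A^{2}+B^{2}+[A,a]\equiv A^{2}+B^{2},\\
      A^{2}&=[D,ZA]+[ZD^{2},Z]\equiv[D,ZA],\\
      B^{2}&=[U,YUY]+[UY,A]+[UY,a]\equiv[U,YUY]+[UY,A],\\
      [UY,A]&=[D,[UY,Z]]+[[UY,D],Z]\equiv[D,[UY,Z]].
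    \end{aligned}
  \end{equation*}
  Therefore $a^{2}\equiv[D,ZA+[UY,Z]]+[U,YUY]$. The same identities hold for $d,u,y,z$, with every error term equal to zero. They show that:
  \begin{equation*}
    (y',z')=(yuy,\;z[d,z]+[uy,z])
  \end{equation*}
  is a cycle, and we have proved:
  \begin{equation}\label{eq:frobenius}
    \Res(y',z')=\tr(a^{2})=\Res(y,z).
  \end{equation}
  Since $u$ and $y$ commute in $H_{*}(\cE)$, after $j$ iterations the first component has homology class $u^{2^{j}-1}y^{2^{j}}$. This vanishes for large $j$. Subtracting a boundary, we are reduced to a cycle $(0,z)$. Then $[d,z]=0$, so $(y',z')=(0,0)$, and \eqref{eq:frobenius} gives $\Res(0,z)=0$.
\end{proof}

\subsubsection{Proof of Theorem \ref{theorem:residue}}

By Poincar\'e duality on $\Lambda$, it suffices to show that $y(p^{*}\sigma_{!}\ell)\in H^{n-1}(\Lambda)$ vanishes for every map $y:p^{*}L\to k[b-1]$. Regard $y$ as a map $L\to\cO[b-1]$, and put:
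\begin{equation*}
  w=y(\ell)\in H^{b-1}(S^{b};\cO).
\end{equation*}
The class in question is $\sigma_{!}w\in H^{n-1}(M;\cO)=H^{n-1}(\Lambda)$.

We claim that the restriction $w_{x}\in H^{b-1}(F)$ of $w$ to a point is nilpotent, where $F$ is the homotopy fibre of $p$.
\begin{itemize}
\item If $H_{b-1}(L)=0$, then $y$ vanishes on the stalks over $\Lambda$. Lemma \ref{lemma:ghost} gives $y^{\otimes n}=0$, and hence $w_{x}^{n}=0$.
\item If $M$ is simply connected, every class $\eta\in H^{*}(F)$ of positive degree is nilpotent. Indeed, the Eilenberg--Moore filtration of $H^{*}(F)$ is exhaustive, and its steps are invariant under the Steenrod squares \cite{rector}. The steps are finite dimensional, because $H^{*}(M)$ and $H^{*}(\Lambda)$ are. So all the powers $\eta^{2^{j}}$ lie in one finite dimensional graded subspace.
\end{itemize}
The map \eqref{eq:O-to-X} is multiplicative, so $w_{x}$ is nilpotent in $H_{*}(\cE)$. By naturality and Lemma \ref{lemma:nilpotent}:
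\begin{equation*}
  \Res(\sigma_{!}w\cap[M])=\Res(w\cap[S^{b}])=0.
\end{equation*}
Lemma \ref{lemma:top} shows that $\sigma_{!}w\ne\nu$, and thus $\sigma_{!}w=0$.\hfill$\square$

\subsection{Twisting}
\label{sec:twisting}

\subsubsection{Twisted modules}

Put $r=\cat(M)+1$. Let $\cB_{0}$ be either $k$, or the local system $k^{\pi}$ of functions on the fibres of $\tilde{M}\to M$. Let $W_{1},\dots,W_{r}$ be local systems of $\cB_{0}$-modules with homology in non-negative degrees, and let $\gamma_{i}\in H^{2}(M;W_{i})$. Consider the tensor product of trivial square-zero extensions:
\begin{equation*}
  \cB=(\cB_{0}\oplus W_{1})\otimes_{\cB_{0}}\dots\otimes_{\cB_{0}}(\cB_{0}\oplus W_{r}).
\end{equation*}
The rule $v\mapsto 1+v$ maps $W_{i}$ to the spectrum of units $\mathit{gl}_{1}\cB$. The sum of the images of the $\gamma_{i}$ is a class $\tau\in H^{2}(M;\mathit{gl}_{1}\cB)$. The group $\mathit{BGL}_{1}\cB$ acts on $\cB$-modules by tensor product, so $\tau$ defines a local system $\cC$ of $\cB$-linear categories: the $\tau$-twisted $\cB$-modules.

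Suppose that $\sigma:S^{m}\to M$, $m\ge 2$, is a based sphere along which $\cB_{0}$ and the $W_{i}$ are constant. Then $\sigma^{*}\tau$ is an element of $\pi_{m-2}\mathit{GL}_{1}\cB_{x}$. It corresponds to the following element of $H_{m-2}(\cB)$:
\begin{equation*}
  \xi_{\sigma}=\sum_{i}\gamma_{i}(\sigma)\ \text{ if }m\ge 3,\qquad
  \xi_{\sigma}=\prod_{i}(1+\gamma_{i}(\sigma))-1\ \text{ if }m=2.
\end{equation*}
Let $\mathfrak{a}\subset H_{*}(\cB)$ be the smallest ideal which is invariant under $H_{*}(\Omega M)$ and contains all of these $\xi_{\sigma}$.

\begin{lemma}\label{lemma:twisting}
  Let $p^{*}\cB\to\cB'$ be a map of local systems of commutative algebras on $\Lambda$ which sends $p^{*}\tau$ to zero. Suppose that the stalk of $\cB'$ lies in the thick subcategory of $\cB$-modules generated by $\cB_{0}$. Let $J\to\cB$ be a map from a finite local system such that the image of $H_{*}(J)$ lies in $\mathfrak{a}$. Then any product of $r$ elements of this image vanishes in $H_{*}(\cB')$.
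\end{lemma}
\begin{proof}
  The augmentation $\cB\to\cB_{0}$ kills $\tau$, so $\cB_{0}$ is a flat section of $\cC$. Let $\cA$ be its algebra of endomorphisms. By Morita theory, the category of $\cA$-modules is the ind-completion of the thick subcategory of $\cC$ generated by $\cB_{0}$. In particular it is $\cB$-linear and twisted by $\tau$.

  A trivialization of $p^{*}\tau$ over $\cB'$ gives a flat section of $p^{*}\cC$ with stalk $\cB'$. By hypothesis we may view it as a $p^{*}\cA$-module. Let $E$ be its tensor product with $K$, and form $R$ and $X$ as in \S\ref{sec:local-system}. The categories $\cQ_{x}$ are $\cB$-linear, so there is a map of local systems of algebras $\cB\to X$.

  The kernel of $H_{*}(\cB)\to H_{*}(X)$ is an $H_{*}(\Omega M)$-invariant ideal. We claim that it contains each $\xi_{\sigma}$. Over the sphere $\sigma$, the local system $\cQ$ is obtained from a constant one by clutching with the family of autoequivalences $S^{m-1}\to\mathit{BGL}_{1}\cB_{x}$ classified by $\sigma^{*}\tau$. The flat section $R$ gives a null-homotopy of the family of objects obtained by applying these autoequivalences to $R_{x}$. So the image of $\sigma^{*}\tau$ in $\pi_{m-2}\mathrm{Aut}(R_{x})$ is trivial, which is the claim.

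  Thus $J\to X$ vanishes on the homology of a stalk, and $J^{\otimes r}\to\cB\to X$ is null by Lemma \ref{lemma:ghost}. The functor $G$ commutes with colimits and with tensoring by local systems, hence with tensoring by $\cA$-bimodules; in particular it is $\cB$-linear. So under Lemma \ref{lemma:global-sections} this map corresponds to the action $p^{*}J^{\otimes r}\otimes E\to E$, which is therefore null. Evaluate it on the unit of the stalk $\cB'\otimes K$.
\end{proof}

\subsubsection{Proof of Theorem \ref{theorem:twisting}\ref{twist:finite}}

Suppose $\dim f(V)\ge r$. Choose homogeneous elements $v_{j}=w_{j}\cdot\gamma(\sigma_{j})$, $j=1,\dots,r$, with $w_{j}\in H_{*}(\Omega M)$, such that the $f(v_{j})$ are linearly independent. Take:
\begin{equation*}
  \cB_{0}=k,\qquad W_{i}=L[-2],\qquad\gamma_{i}=\gamma,\qquad\cB'=(k\oplus L'[-2])^{\otimes r}.
\end{equation*}
The map $p^{*}\cB\to\cB'$ induced by $f$ kills $p^{*}\tau$, and $\cB'$ is an iterated extension of finitely many shifts of $k$.

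Each $\xi_{\sigma_{j}}$ defines a map to $\cB$ from a shift of the free local system $C_{*}(\Omega M)$. Since $\cB$ has bounded homology, this map factors through a Postnikov truncation, which is finite because $M$ is simply connected. Let $J$ be the sum of these truncations. The image of $H_{*}(J)$ lies in $\mathfrak{a}$ and contains:
\begin{equation*}
  w_{j}\cdot\xi_{\sigma_{j}}=\sum_{i=1}^{r}1\otimes\dots\otimes\underset{i}{v_{j}}\otimes\dots\otimes 1+(\text{terms involving at least two factors}).
\end{equation*}
In the product of these $r$ elements only the leading terms survive, since each factor is a square-zero extension. Its image in $H_{*}(\cB')$ is the sum of $f(v_{\rho(1)})\otimes\dots\otimes f(v_{\rho(r)})$ over all permutations $\rho$. This is non-zero, contradicting Lemma \ref{lemma:twisting}.\hfill$\square$

\subsubsection{Proof of Theorem \ref{theorem:twisting}\ref{twist:infinite}}

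Suppose that $S$ exists. As $\pi$ is infinite, there is a radius such that every ball of that radius, in a left invariant word metric, contains $r$ elements of $S$. Take a maximal family of disjoint balls of this radius, and $r$ elements of $S$ in each. This yields disjoint syndetic subsets $S_{1},\dots,S_{r}\subset S$. By linear independence there are classes $\beta_{i}\in H^{m}(\tilde{M})$ which vanish on $\tilde{\Lambda}$ and satisfy:
\begin{equation*}
  \beta_{i}(g\sigma)=1\ \text{ for }g\in S_{i},\qquad\beta_{i}(g\sigma)=0\ \text{ for }g\in S\setminus S_{i}.
\end{equation*}
Take $\cB_{0}=k^{\pi}$ and $W_{i}=k^{\pi}x_{i}$, with $x_{i}$ of degree $m-2$. Let $\gamma_{i}$ be $\beta_{i}\in H^{m}(\tilde{M})=H^{2}(M;W_{i})$. The characteristic function of $\tilde{\Lambda}$ is a flat idempotent $e$ of $p^{*}\cB_{0}$. The algebra $\cB'=e\,p^{*}\cB$ satisfies the hypotheses of Lemma \ref{lemma:twisting}.

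An element of $H_{*}(\cB)$ is a function from $\pi$ to $k[x_{1},\dots,x_{r}]/(x_{1}^{2},\dots,x_{r}^{2})$, and $\pi$ acts by right translations. The function $\xi_{\sigma}$ equals $x_{i}$ on $S_{i}$. Thus $\mathfrak{a}$ contains the product of $x_{i}$ with the characteristic function of any right translate of $S_{i}$. Finitely many such translates cover $\pi$, so $x_{i}\in\mathfrak{a}$. Apply Lemma \ref{lemma:twisting} with $J$ the constant local system spanned by the $x_{i}$. It gives $e\,x_{1}\cdots x_{r}=0$, which is false.\hfill$\square$

\subsection{Dual spheres}
\label{sec:dual-spheres}

\begin{proof}[Proof of Theorem \ref{theorem:dual}]
  Suppose there is a chordless Legendrian, and put $a_{i}=\dim\sigma_{i}$.

  If $\pi_{1}(M)$ is finite we may replace $M$ by $\tilde{M}$. Let $\beta_{i}\in H^{a_{i}}(M)$ be Poincar\'e dual to $\sigma_{i}'$. Then $p^{*}\beta_{i}=0$ by Theorem \ref{theorem:residue}. Apply Theorem \ref{theorem:twisting}\ref{twist:finite} to the constant local system $L=\bigoplus k[a_{i}]$, with $\gamma=(\beta_{1},\dots,\beta_{r})$ and $f$ the identity of $p^{*}L$. The values $\gamma(\sigma_{j})$ form a basis of $H_{*}(L)$. Thus $r\le\cat(M)$, a contradiction.

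  If $\pi=\pi_{1}(M)$ is infinite, use the local system $L=k[\pi]$, whose cohomology is the compactly supported cohomology of $\tilde{M}$. Theorem \ref{theorem:residue} says that the Poincar\'e dual of $\sigma_{1}'$ vanishes on the whole preimage of $\Lambda$. So every translate $g\sigma_{1}'$ has zero intersection number with $p_{*}H_{a_{1}}(\tilde{\Lambda})$. Let $S\subset\pi$ be a maximal $\rho$-separated subset, with $\rho$ so large that $g\sigma_{1}$ and $g'\sigma_{1}'$ are disjoint for distinct $g,g'\in S$. Then $S$ is syndetic, and the classes $g\sigma_{1}$, $g\in S$, are independent modulo $p_{*}H_{a_{1}}(\tilde{\Lambda})$. This contradicts Theorem \ref{theorem:twisting}\ref{twist:infinite}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:four}]
  Every class in $H_{2}(\tilde{M})$ is spherical. If $\pi_{1}(M)$ is infinite, Theorem \ref{theorem:dual} applies directly. Otherwise we may assume that $M$ is simply connected, so $\cat(M)\le 2$ and Theorem \ref{theorem:dual} applies when $b_{2}\ge 3$.

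  In the remaining cases $M$ is the target of a submersion from a product of spheres, and so has the chord property by \cite{BC}. Indeed, if $b_{2}$ is $1$ or $2$, consider the principal torus bundle classified by a basis of $H^{2}(M;\Z)$. Its total space is a homotopy $5$-sphere, or a $2$-connected $6$-manifold with $\chi=0$. It is therefore diffeomorphic to $S^{5}$ or $S^{3}\times S^{3}$ by \cite{smale,KM}. If $b_{2}=0$, then $M$ is $h$-cobordant to $S^{4}$ by \cite{KM}, so $M\times S^{2}$ is diffeomorphic to $S^{4}\times S^{2}$.
\end{proof}

\subsection{Connected sums}
\label{sec:connected-sums}

Write $M=P\#Q=P^{\circ}\cup_{N}Q^{\circ}$, where $N$ is the separating $(n-1)$-sphere. We derive a contradiction from the existence of $\Lambda$ in three situations, and then reduce Theorem \ref{theorem:sums} to them.

\subsubsection{Both summands have infinite fundamental group}
\label{sec:both-infinite}

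The lifts of $N$ cut $\tilde{M}$ into non-compact pieces, so they are linearly independent in $H_{n-1}(\tilde{M})$. The space $H_{n-1}(\tilde{\Lambda})$ has dimension at most one. After discarding at most one lift, the others are independent modulo $p_{*}H_{n-1}(\tilde{\Lambda})$. A cofinite subset of an infinite group is syndetic, and $n-1\ge 2$, so this contradicts Theorem \ref{theorem:twisting}\ref{twist:infinite}.

\subsubsection{The residue theorem for the separating sphere}

From now on $Q$ is simply connected and not spherelike. Let $m$ be the least positive degree in which $H_{m}(Q)\ne 0$, so $2\le m\le n-2$. By the mod $2$ Hurewicz theorem there are a sphere $\sigma:S^{m}\to Q^{\circ}$ and a class:
\begin{equation*}
  \beta\in H^{m}(Q^{\circ},N)=H^{m}(M,P^{\circ})\quad\text{with }\beta(\sigma)=1.
\end{equation*}
Let $L$ be one of the following local systems on $P$, pulled back by the map $M\to P$ which collapses $Q^{\circ}$:
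\begin{itemize}
\item $L=k[\pi_{1}P]$, if $\pi_{1}(P)$ is infinite;
\item $L=C_{*}(\Omega P)$, if $P$ is simply connected.
\end{itemize}
Then $L$ is constant over $Q^{\circ}$, where the unit defines a section $\ell$. Since $\beta$ is supported in $Q^{\circ}$, we obtain a class $\gamma=\beta\cup\ell\in H^{m}(M;L)$ with $\gamma(\sigma)=\ell$.

\begin{lemma}\label{lemma:neck}
  There is a section $e\in H^{0}(\Lambda;p^{*}L)$ such that $p^{*}\gamma=p^{*}\beta\cup e$.
\end{lemma}
\begin{proof}
  Let $L_{\beta}$ be the fibre of the map $\beta:k\to k[m]$ of local systems on $M$. There is an exact triangle:
  \begin{equation}\label{eq:neck-triangle}
    L[m-1]\xrightarrow{\ \iota\ }L_{\beta}\otimes L\longrightarrow L\xrightarrow{\ \beta\ }L[m].
  \end{equation}
  The trivialization of $\beta$ over $P^{\circ}$ is a section $s$ of $L_{\beta}$ over $P^{\circ}$ which lifts $1$. The relative class $\beta$ is the obstruction to extending this lift over $M$. Hence its image in $H^{1}(Q^{\circ},N;L_{\beta})$ is the coboundary of $s|_{N}$. Multiplying by $\ell$, we find that $\iota(\gamma)\in H^{1}(M;L_{\beta}\otimes L)$ is the Poincar\'e dual of $N$, equipped with the section $s\otimes\ell$.

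  Theorem \ref{theorem:residue} applies with $b=n-1$. Indeed, either $M$ is simply connected, or the homology of $L_{\beta}\otimes L$ lies in degrees $0$ and $m-1<n-2$. Thus $\iota(p^{*}\gamma)=0$, and the lemma follows from the long exact sequence of \eqref{eq:neck-triangle}.
\end{proof}

\subsubsection{One summand has infinite fundamental group}
\label{sec:one-infinite}

Suppose that $\pi=\pi_{1}(P)$ is infinite. Then $\tilde{M}$ contains one copy of $Q^{\circ}$ for each element of $\pi$, and $\gamma\in H^{m}_{c}(\tilde{M})$ is the class $\beta$ in one of these copies. The translates of $\gamma$ are dual to the lifts of $\sigma$.

If $\tilde{\Lambda}$ is non-compact, then $H^{0}(\Lambda;p^{*}L)=0$. By Lemma \ref{lemma:neck}, every translate of $\gamma$ vanishes on $\tilde{\Lambda}$. If $\tilde{\Lambda}$ is compact, then all but finitely many translates vanish on it, by their supports. In both cases, all but finitely many lifts of $\sigma$ are linearly independent modulo $p_{*}H_{m}(\tilde{\Lambda})$. This contradicts Theorem \ref{theorem:twisting}\ref{twist:infinite}.

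\subsubsection{Both summands are simply connected}
\label{sec:both-simply-connected}

Suppose that $P$ is simply connected and that $H_{*}(\Omega P^{\circ})\to H_{*}(\Omega P)$ has infinite dimensional image. This image is contained in $H_{*}(\Omega M)\cdot\ell\subset H_{*}(L)$. So we can choose a Postnikov truncation $L_{1}$ of $L[m]$ in whose homology $H_{*}(\Omega M)\cdot\ell$ has dimension at least $\cat(M)+2$.

The local system $L_{1}$ is finite, has homology in degrees $\ge 2$, and is constant along $\sigma$. View $\gamma$ as an element of $H^{0}(M;L_{1})$. Let $f:p^{*}L_{1}\to L'$ be the map to the cone of $e:k[m]\to p^{*}L_{1}$. Then $f(p^{*}\gamma)=0$ by Lemma \ref{lemma:neck}, and the kernel of $f$ on the homology of a stalk has dimension at most one. Hence $\dim f(V)>\cat(M)$, contradicting Theorem \ref{theorem:twisting}\ref{twist:finite}.

\subsubsection{Proof of Theorem \ref{theorem:sums}}

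Case \ref{case:rich} is \S\ref{sec:both-simply-connected}, with $P=M_{1}$. It remains to treat cases \ref{case:nsc} and \ref{case:three}.

Suppose first that $\pi_{1}(M)$ is infinite. If every summand has infinite fundamental group, apply \S\ref{sec:both-infinite}. Otherwise, say $\pi_{1}(M_{j})$ has finite order $d$. Then $M$ has a $d$-fold cover $P\#Q$, where $Q=\tilde{M}_{j}$ and $P$ is the sum of $d$ copies of $M_{1}\#\cdots\#M_{j-1}$. The group $\pi_{1}(P)$ is infinite, so \S\ref{sec:one-infinite} applies.

Suppose now that $\pi_{1}(M)$ is finite. In both remaining cases, $\tilde{M}$ is a sum of at least three simply connected manifolds which are not spherelike. Write $\tilde{M}=P\#Q$ with $P=P_{1}\#P_{2}$, where none of $P_{1},P_{2},Q$ is spherelike. As above, $P_{i}^{\circ}$ contains a sphere which is non-zero in $H_{*}(P_{i})$. Its adjoint $u_{i}\in H_{*}(\Omega P_{i})$ is non-zero and has positive degree. The algebra $H_{*}(\Omega(P_{1}\vee P_{2}))$ is the free product of $H_{*}(\Omega P_{1})$ and $H_{*}(\Omega P_{2})$ \cite{lemaire}, so all powers of $u_{1}u_{2}$ are non-zero in it. These powers lie in the image of:
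\begin{equation*}
  H_{*}(\Omega P^{\circ})\to H_{*}(\Omega P)\to H_{*}(\Omega(P_{1}\vee P_{2})).
\end{equation*}
So the first map has infinite dimensional image, and \S\ref{sec:both-simply-connected} applies.\hfill$\square$

\appendix

\section{Sheaf quantization of a chordless Legendrian}
\label{sec:appendix}

In this appendix we prove Theorem \ref{theorem:quantization}. Sheaves take values in $K$-modules. The Reeb flow $\phi_{t}$ is generated by a positive $1$-homogeneous Hamiltonian $H$, and we put $\Lambda_{t}=\phi_{t}(\Lambda)$. These Legendrians are pairwise disjoint. After applying a small contactomorphism to both $\Lambda$ and the contact form, we may assume that $\Lambda$ is real analytic. Statements about microsupports refer to the complement of the zero section.

\subsection{Results from microlocal sheaf theory}

Let $\Sh_{\Lambda}(M)$ be the category of sheaves with microsupport in $\Lambda$, and let $\mu:\Sh_{\Lambda}(M)\to\mu\mathit{sh}_{\Lambda}(\Lambda)$ be microlocalization. It commutes with colimits and with tensoring by local systems, and it kills local systems. We use the following known facts.
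\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The stack $\mu\mathit{sh}_{\Lambda}$ is a twisted form of the stack of local systems on $\Lambda$ \cite{guillermou,NS}. Over $\mathbb{F}_{2}$, the only invertible modules are shifts and they have no non-trivial automorphisms, so the twist is a class in $H^{1}(\Lambda;\Z)$. It becomes trivial over $K$, because $K[1]\simeq K$. We fix an identification of $\mu\mathit{sh}_{\Lambda}(\Lambda)$ with local systems of $K$-modules.
\item\label{S2} For a contact isotopy with Hamiltonian $h_{t}$, every sheaf $F$ on $M$ extends uniquely to a sheaf on $M\times\R$ with microsupport in $\set{\tau+h_{t}=0}$, its \emph{movie} \cite{GKS}. Here $\tau$ is dual to $t$. The slices $F\mapsto F_{t}$ are autoequivalences which move microsupports by the isotopy. If $h_{t}\ge 0$ there are continuation maps $F_{s}\to F_{t}$ for $s\le t$, which are microlocal isomorphisms away from the support of the isotopy \cite{kuo}. Unless otherwise stated, the isotopy is $\phi_{t}$.
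\item\label{S3} If the microsupports of $F$ and $F_{t}'$ are disjoint for $a<t\le b$, then $\Hom(F,F_{a}')\to\Hom(F,F_{b}')$ is an isomorphism \cite{kuo,KL}.
\item\label{S4} For $F,F'\in\Sh_{\Lambda}(M)$ and small $\epsilon>0$ there is an exact triangle \cite{KL}:
  \begin{equation*}
    \Hom(F,F_{-\epsilon}')\to\Hom(F,F')\to\Hom(\mu F,\mu F').
  \end{equation*}
\item\label{S5} For small $\epsilon>0$, every $E\in\mu\mathit{sh}_{\Lambda}(\Lambda)$ is the microlocalization along $\Lambda$ of a sheaf with microsupport in $\Lambda\cup\Lambda_{\epsilon}$. This is the doubling construction; see \cite[\S 4]{KL} and \cite{guillermou,NS}.
\end{enumerate}
By the uniqueness in \ref{S2}, taking movies commutes with tensoring by local systems.

\subsection{Finite speed of propagation}

\begin{lemma}\label{lemma:interleaving}
  Let $F$ be any sheaf on $M$, and let $U$ be a convex open set containing $x$. Then $(F_{t}|_{U})$ is interleaved with the sequence of constant sheaves $(F_{t,x})$, naturally in $F$. In particular $\colim_{t\to\infty}F_{t}$ and $\lim_{t\to-\infty}F_{t}$ are local systems.
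\end{lemma}
\begin{proof}
  Contract $U$ to $x$ along geodesics, with parameter $\lambda$, and pull the movie of $F$ back along this homotopy. The pullback is non-characteristic, because $\tau=-H<0$ on the microsupport of the movie. If $\lambda^{*}$ is dual to $\lambda$, its microsupport therefore satisfies $|\lambda^{*}|\le-C\tau$ for some constant $C$. By the microlocal cut-off lemma \cite[\S 5.2]{KS}, its slices form a functor on pairs $(\lambda,t)$, ordered by $t'-t\ge(C+1)|\lambda'-\lambda|$. Restricting to $\lambda=0$ and $\lambda=1$ gives the interleaving.
\end{proof}

\subsection{Removing the second copy of the Legendrian}

\begin{lemma}\label{lemma:surjective}
  The functor $\mu$ is essentially surjective.
\end{lemma}
\begin{proof}
  Given $E$, start with the sheaf from \ref{S5}. Since $\Lambda$ is chordless, $\Lambda\cup\Lambda_{c}$, $c>0$, is a Legendrian isotopy. It is generated by $H$ times a cut-off function which vanishes near $\Lambda$ and equals $1$ near $\Lambda_{c}$. Take the movie for this isotopy, and then the Reeb movie in a second parameter $s$. Setting $t=s+c$, we obtain a sheaf on $M\times\set{s<t}$ with slices $W_{s,t}$, such that $W_{0,t}$ has microlocalization $E$ along $\Lambda$. Let $\varsigma,\tau$ be dual to $s,t$. The microsupport of this sheaf lies in the union of:
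  \begin{itemize}
  \item the movie of $\Lambda_{s}$, on which $\varsigma=-H$ and $\tau=0$;
  \item the movie of $\Lambda_{t}$, on which $\varsigma=0$ and $\tau=-H$.
  \end{itemize}

  Let $\mathbf{F}$ be the sheaf on $M\times\R_{s}$ obtained as the colimit of the continuation maps as $t\to\infty$. Locally in $s$, it can be computed along the slices $t=j$, or along the slices $t=s+j$, as $j\to\infty$. The microsupport of a colimit lies in the closure of the union of the microsupports. The first computation puts the microsupport of $\mathbf{F}$ in the union of $\set{\varsigma=0}$ with the movie of $\Lambda_{s}$. The second puts it in $\set{\varsigma=-H}$. Hence it lies in the movie of $\Lambda_{s}$, and $\mathbf{F}$ is the movie of a sheaf $F\in\Sh_{\Lambda}(M)$.

  For $s<1<t$, the map $W_{s,1}\to W_{s,t}$ is a microlocal isomorphism along $\Lambda_{s}$. So its cone, as a sheaf on $M\times\set{s<1}$, has microsupport in $\set{\varsigma=0}$, and is independent of $s$. Passing to the colimit, the cone $Z$ of $W_{s,1}\to F_{s}$ is independent of $s$. Its microsupport lies in $\Lambda_{s}\cup\Lambda_{1}$ for every $s<1$, and therefore in $\Lambda_{1}$. Taking $s=0$ gives $\mu F\simeq E$.
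\end{proof}

\subsection{Proof of Theorem \ref{theorem:quantization}}

Let $\cN\subset\Sh_{\Lambda}(M)$ consist of those $F$ with $\Hom(F,L)=0$ for all local systems $L$. It is closed under colimits and under tensoring by local systems.

Let $F\in\cN$ and $F'\in\Sh_{\Lambda}(M)$. By \ref{S3}, the complex $\Hom(F,F_{t}')$ is constant for $t\ge 0$, and also for $t<0$. The latter value equals $\Hom(F,\lim_{t\to-\infty}F_{t}')$, which vanishes by Lemma \ref{lemma:interleaving}. By \ref{S4}:
\begin{equation}\label{eq:hom-pattern}
  \Hom(F,F_{t}')\simeq\left\{
    \begin{aligned}
      &\Hom(\mu F,\mu F')&&\text{ for }t\ge 0,\\
      &0&&\text{ for }t<0.
    \end{aligned}\right.
\end{equation}
In particular $\mu|_{\cN}$ is fully faithful.

For any $F\in\Sh_{\Lambda}(M)$, the fibre of $F\to\colim_{t}F_{t}$ has the same microlocalization as $F$, by Lemma \ref{lemma:interleaving}. It lies in $\cN$, since local systems have constant movies and so $\Hom(F_{t},L)$ is independent of $t$. With Lemma \ref{lemma:surjective}, this shows that $\mu|_{\cN}$ is an equivalence. Its inverse $\Phi$ commutes with colimits and with tensoring by local systems on $M$, because $\mu$ does. Define:
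\begin{equation*}
  G_{t}(E)=\Phi(E)_{t}.
\end{equation*}

For $\cA=k$, properties \ref{G1} and \ref{G2} are \eqref{eq:hom-pattern} and Lemma \ref{lemma:interleaving}. For general $\cA$, the functor $G$ takes $p^{*}\cA$-modules to $\cA$-modules, since it commutes with tensoring by local systems. Property \ref{G1} follows by applying the case $\cA=k$ to each term of the bar resolution, and \ref{G2} follows from the naturality in Lemma \ref{lemma:interleaving}.

For \ref{G3}, let $x$ be a regular value of the projection of $\Lambda\times\R$ to $M$, $(z,t)\mapsto\phi_{t}(z)$. In a bounded interval of time, the front of $\Lambda_{t}$ crosses $x$ finitely many times, always transversally and at smooth points. The stalk $G_{t,x}$ changes only at these times, each crossing contributing a microstalk \cite[\S 7.5]{KS}. For $E=K$ these microstalks have rank one.\hfill$\square$

\end{document}
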